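\documentclass[12pt,a4paper,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}
{\bigskip\noindent{\sc Proof.}\ \ \rm }{\hfill$\Box$\bigskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\title{A tensorization theorem without positivity for norms of Wick
products and multilinear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\numberwithin{equation}{section}

\begin{abstract}
The sharp inequalities for Gaussian Wick products pass from one
dimension to all dimensions by Minkowski's inequality, which needs a
positive kernel. For other kernels, the norm of a tensor product can
exceed the product of the norms. We prove that on Hilbert spaces
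this excess is completely determined by two conjugate copies: every
multilinear form $T$ satisfies
$\|(T\otimes\overline T)^{\otimes n}\|=\|T\otimes\overline T\|^n$
for all $n$. It follows that, for an arbitrary product measure and
an even $r$, an $L^2\times L^2\to L^r$ inequality for Wick products
holds in infinite dimension if and only if it holds in dimension
two. The same theorem gives a two--copy formula for the regularized
maximal output $p$--norm of every real quantum channel, for
$p=2,3,\dots,\infty$. It also proves weak multiplicativity for all
channels and all $p>1$, with the optimal exponent $1/2$ for
$p=2,3,\dots,\infty$, and determines the regularized relative
entropy of entanglement of the antisymmetric state.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\R$ with finite moments of
every order. Let $\diamond$ and $\Gamma(c)$ be the Wick product and
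the second quantization operators of $\mu^{\otimes d}$. To multiply
functions of infinitely many variables, one needs inequalities
\begin{eqnarray}
\|\Gamma(a)\varphi\diamond\Gamma(b)\psi\|_r & \leq &
C\,\|\varphi\|_p\cdot\|\psi\|_q \label{wick}
\end{eqnarray}
in which $C$ does not depend on $d$. For the Gaussian measure and
$a^2+b^2=1$, Kuo, Sait\^o and Stan \cite{kss} obtained $C=1$ for
$p=q=r=2$. Necessary conditions valid for every $\mu$ were found in
\cite{ls}. Da Pelo, Lanconelli and Stan \cite{dls} proved the
Gaussian inequality, with $C=1$ and $a^2+b^2=1$, whenever
\begin{eqnarray*}
\frac{a^2}{p-1}+\frac{b^2}{q-1} & = & \frac{1}{r-1};
\end{eqnarray*}
see also \cite{dls2}. They write the Wick product as a convolution,
reduce to $d=1$ by Minkowski's inequality, and finish with Lieb's
theorem \cite{l90}. The reduction works because the kernel is
positive. For a general $\mu$ the Wick product need not have a
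positive kernel, and this step is not available.

\par The obstacle is already present in finite dimensional Hilbert
spaces. Two $k$--linear forms always satisfy
$\|T\otimes S\|\geq\|T\|\cdot\|S\|$. Equality holds for $k\leq2$,
and for kernels with non--negative entries \cite{zch}, but not in
general. For example, the determinant on $\C^3\times\C^3\times\C^3$
has norm $1$, while evaluation on three identity matrices gives
\begin{eqnarray}
\|\det\otimes\det\| & \geq & 2/\sqrt3. \label{det}
\end{eqnarray}
It is thus conceivable that the norm per copy keeps growing as more
copies are added, so that no fixed dimension decides an inequality
such as (\ref{wick}).

\par This question has been studied most closely for quantum
channels. Let $\nu_p(\Phi)$ be the largest Schatten $p$--norm of an
output state of $\Phi$. In \cite{ahw} it was conjectured that $\nu_p$
is multiplicative. This was disproved for large $p$ in \cite{wh} and
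for all $p>1$ in \cite{hw}, and the entropic version was disproved
in \cite{has}. The examples of \cite{hw} pair a channel with its
complex conjugate. It remained to be seen whether more copies can
produce larger violations. In particular, Harrow and Montanaro
\cite{hm,mon} asked whether
\begin{eqnarray}
\nu_p(\Phi^{\otimes n}) & \leq & \nu_p(\Phi)^{\alpha n}
\label{weak}
\end{eqnarray}
holds with some $\alpha>0$ independent of $\Phi$ and $n$. For
$p=\infty$, this {\em weak multiplicativity} was proven for random
channels in \cite{mon} and for the antisymmetric subspace in
\cite{csw}. A rate that depends on the dimension was obtained in
\cite{lw}. For random orthogonal channels, an asymptotic optimality
of pairing the copies was shown in \cite{fn}. Tensorization and
Gaussian optimality have recently been established for particular
quantum kernels \cite{bm,qx}. To our knowledge, no result of this
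kind was known for an arbitrary kernel.

\par In this paper we prove that nothing new happens after two
conjugate copies. For every multilinear form $T$ on finite
dimensional complex Hilbert spaces, and every $n\geq1$,
\begin{eqnarray}
\|(T\otimes\overline T)^{\otimes n}\| & = &
\|T\otimes\overline T\|^n. \label{main1}
\end{eqnarray}
More generally, any $k$--linear forms $T_1,\dots,T_n$ satisfy
\begin{eqnarray}
\|T_1\otimes\cdots\otimes T_n\| & \leq &
\prod_{j=1}^n\|T_j\otimes\overline{T_j}\|^{1/2}. \label{main2}
\end{eqnarray}
By (\ref{det}), a single copy would not be enough.

\par We then extend (\ref{main1}) and (\ref{main2}) to multilinear
maps with values in $L^r$, commutative or not, for even $r$. For an
arbitrary $\mu$, real $a$ and $b$, and $p=q=2$, the best constants
$C_d$ in (\ref{wick}) therefore satisfy
\begin{eqnarray*}
C_{2d} & = & C_2^{\,d}.
\end{eqnarray*}
Finally, we prove (\ref{weak}) for all channels and all $p>1$. For
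$p=2,3,\dots,\infty$ we obtain $\alpha=1/2$, together with an exact
two--copy formula.

\par The identities are not claimed for other exponents, or for the
von Neumann entropy. Also, if $T$ is not real, (\ref{main2}) bounds
the growth rate of $\|T^{\otimes n}\|$ but need not determine it.

\par Section 2 collects the definitions and the facts about entropy
that we use. Section 3 contains two lemmas connecting tensor powers
with product states, which together replace Minkowski's inequality.
The main theorem and its consequences are proven in Section 4.

\section{Background}

Let $X_1,\dots,X_k$ be finite sets, and give each $\C^{X_i}$ the
Euclidean norm. A $k$--linear form on
$\C^{X_1}\times\cdots\times\C^{X_k}$ is identified with its kernel:
\begin{eqnarray*}
T(\xi_1,\dots,\xi_k) & = &
\sum_{x=(x_1,\dots,x_k)}T(x)\,\xi_1(x_1)\cdots\xi_k(x_k).
\end{eqnarray*}
Its norm $\|T\|$ is the maximum of $|T(\xi_1,\dots,\xi_k)|$ over unit
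vectors. The form $\overline T$ has the kernel $\overline{T(x)}$, and
$T$ is called {\em real} if $T=\overline T$. If $S$ is a $k$--linear
form on the spaces $\C^{Y_i}$, then $T\otimes S$ is the $k$--linear
form on the spaces $\C^{X_i\times Y_i}$ with kernel $T(x)S(y)$.
Clearly,
\begin{eqnarray}
\|\overline T\|=\|T\|,\qquad
\|T\otimes S\|=\|S\otimes T\|\geq\|T\|\cdot\|S\|. \label{super}
\end{eqnarray}
A vector of $\C^{X\times Y}$ will be regarded as an $X\times Y$
matrix $F$. For matrices, $\|\cdot\|_p$ is the Schatten norm, and a
{\em contraction} is a matrix with $\|C\|_\infty\leq1$.

\par We next recall the Wick product. Let $P_0,P_1,\dots$ be the
monic orthogonal polynomials of $\mu$. If the support of $\mu$ has
only $s$ points, we put $P_n=0$ for $n\geq s$. For a multi--index
$\alpha$, let $P_\alpha(x)=\prod_jP_{\alpha_j}(x_j)$. On the complex
polynomials in $L^2(\mu^{\otimes d})$, the Wick product and the
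second quantization operators are given by
\begin{eqnarray}
P_\alpha\diamond P_\beta=P_{\alpha+\beta},\qquad
\Gamma(c)P_\alpha=c^{|\alpha|}P_\alpha. \label{defwick}
\end{eqnarray}
Thus $P_\alpha\diamond P_\beta$ is the projection of
$P_\alpha P_\beta$ on the chaos of order $|\alpha|+|\beta|$.

\par A {\em state} is a positive semidefinite matrix of trace one.
The marginal on $\C^X$ of a unit vector $F\in\C^{X\times Y}$ is the
state $FF^*$. We use natural logarithms, and write
\[
H(\rho)=-\tr\rho\log\rho,\qquad
D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma).
\]
For a state of several systems, we put $H(A|B)=H(AB)-H(B)$,
$I(A:B)=H(A)-H(A|B)$, and $I(A:B|C)=H(A|C)-H(A|BC)$. Conditioning on
a classical variable amounts to averaging over its values. The
following facts are standard; see \cite{wat} for the first three and
\cite{af} for the last.

\begin{theorem}\label{facts}
All systems below are finite dimensional.
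\begin{itemize}
\item[(a)] $D$ does not increase under partial traces or
measurements, and $\|\rho-\sigma\|_1^2\leq2D(\rho\|\sigma)$.
\item[(b)] $H(A|BC)\leq H(A|B)$ and $|H(A|B)|\leq\log\dim A$.
\item[(c)] If $Z$ is classical and takes at most $L$ values, then
$I(Z:B)\leq\log L$ and $I(Z:B)\leq\log\dim B$.
\item[(d)] If $t=\|\rho-\sigma\|_1\leq1$, then the values of $H(A|B)$
in the states $\rho$ and $\sigma$ differ by at most
$4t\log\dim A-2t\log t-2(1-t)\log(1-t)$.
\end{itemize}
\end{theorem}

For each $\kappa\geq2$ we fix an informationally complete measurement
on $\C^\kappa$. This is a family of positive matrices
$M_1,\dots,M_L$ that add up to $I$ and span all the
$\kappa\times\kappa$ matrices. It detects correlations with a
second system, uniformly in the dimension of that system.

\begin{lemma}\label{measure}
For every $\eta>0$ there is $K=K(\kappa,\eta)$ with the following
property. If $\dim A=\kappa$, $Z$ is the outcome of the above
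measurement on $A$, and $B$ is any finite dimensional system, then in
every state of $AB$,
\begin{eqnarray}
I(A:B) & \leq & \eta+K\cdot I(Z:B). \label{ic}
\end{eqnarray}
\end{lemma}

\begin{proof}
Choose matrices $R_z$ such that $X=\sum_z\tr(M_zX)R_z$ for all $X$,
and let $c=\max_z\|R_z\|_1$. For
$Y=\rho_{AB}-\rho_A\otimes\rho_B$ we have $Y=\sum_zR_z\otimes Y_z$,
where $Y_z=\tr_A[(M_z\otimes I)Y]$. By Theorem \ref{facts}(a),
\begin{eqnarray*}
\|Y\|_1 & \leq & c\sum_z\|Y_z\|_1\ =\
c\,\|\rho_{ZB}-\rho_Z\otimes\rho_B\|_1\ \leq\ c\sqrt{2I(Z:B)}.
\end{eqnarray*}
Now $I(A:B)$ is the difference of the values of $H(A|B)$ in the
states $\rho_A\otimes\rho_B$ and $\rho_{AB}$. By Theorem
\ref{facts}(d), there is $\theta=\theta(\kappa,\eta)>0$ such that
$I(Z:B)\leq\theta$ implies $I(A:B)\leq\eta$. Since
$I(A:B)\leq2\log\kappa$ in every state, we may take
$K=2\theta^{-1}\log\kappa$.
\end{proof}

The next lemma contains a weak form of the substate theorem of
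\cite{jrs}, and the factorization lemma of Douglas \cite{dou}.

\begin{lemma}\label{substate}
{\rm (a)} Let $\rho$ and $\Omega$ be states and $\lambda>1$. Then
$\rho\leq\lambda\Omega+\Delta$ for some $\Delta\geq0$ with
$\tr\Delta\leq(D(\rho\|\Omega)+1)/\log\lambda$.

{\rm (b)} If $FF^*\leq G_1+\cdots+G_m$, with all $G_z\geq0$, then
$F=\sum_zG_z^{1/2}C_z$ for some contractions $C_z$.
\end{lemma}

\begin{proof}
(a) Let $\Delta$ be the positive part of $\rho-\lambda\Omega$, and
$\Pi$ the projection on its range. Put $s=\tr\Pi\rho$ and
$t=\tr\Pi\Omega$. Then $0\leq\tr\Delta=s-\lambda t\leq s$. Measuring
$\Pi$, we obtain
\begin{eqnarray*}
D(\rho\|\Omega) & \geq & s\log\frac st+(1-s)\log\frac{1-s}{1-t}
\ \geq\ s\log\lambda-1.
\end{eqnarray*}
(b) The block row $G=(G_1^{1/2},\dots,G_m^{1/2})$ satisfies
$FF^*\leq GG^*$. Hence $\|F^*v\|\leq\|G^*v\|$ for all $v$, and so
$F^*=C^*G^*$ for a contraction $C$. The blocks of $C$ are the
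required matrices.
\end{proof}

\section{A connection between tensor powers and product states}

The first lemma cuts a tensor product in two and doubles each half.
It is the Schwarz inequality of reflection positivity, as used for
instance in \cite{l89}. A closely related argument, for R\'enyi
entropies of integer order, appears in \cite{aflr}.

\begin{lemma}\label{reflection}
Let $T$ and $S$ be $k$--linear forms on the spaces $\C^{X_i}$ and
$\C^{Y_i}$, respectively. Let $F_i=\Omega_i^{1/2}C_i$, where
$\Omega_i$ is a state on $\C^{X_i}$ and $C_i$ is an $X_i\times Y_i$
contraction. Then
\begin{eqnarray}
|(T\otimes S)(F_1,\dots,F_k)|^2 & \leq &
(T\otimes\overline T)(\Omega_1^{1/2},\dots,\Omega_k^{1/2})\cdot
\|S\otimes\overline S\|. \label{rp}
\end{eqnarray}
In particular,
\begin{eqnarray}
\|T\otimes S\|^2 & \leq &
\|T\otimes\overline T\|\cdot\|S\otimes\overline S\|. \label{rp2}
\end{eqnarray}
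\end{lemma}

\begin{proof}
Write $F_i=A_iG_i$, with $A_i=\Omega_i^{1/4}$ and
$G_i=\Omega_i^{1/4}C_i$. For $u\in X_1\times\cdots\times X_k$, let
\[
f(u)=\sum_xT(x)\prod_iA_i(x_i,u_i),\qquad
g(u)=\sum_yS(y)\prod_iG_i(u_i,y_i).
\]
Then $(T\otimes S)(F_1,\dots,F_k)=\sum_uf(u)g(u)$. Expanding the
squares, we get
\begin{eqnarray*}
\sum_u|f(u)|^2 & = &
(T\otimes\overline T)(\Omega_1^{1/2},\dots,\Omega_k^{1/2}),\\
\sum_u|g(u)|^2 & = &
(S\otimes\overline S)
\left(\overline{G_1^*G_1},\dots,\overline{G_k^*G_k}\right).
\end{eqnarray*}
Moreover,
$\|G_i^*G_i\|_2=\|C_i^*\Omega_i^{1/2}C_i\|_2\leq\|\Omega_i^{1/2}\|_2=1$.
The Schwarz inequality now gives (\ref{rp}). By the polar
decomposition, every unit vector $F_i$ has the required form, with
$\Omega_i=F_iF_i^*$. This gives (\ref{rp2}).
\end{proof}

Inequality (\ref{rp}) is easy to evaluate when the $\Omega_i$ are
product states. The second lemma says that this case can always be
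reached, on a positive fraction of the copies and at an arbitrarily
small exponential cost.

\begin{lemma}\label{decomposition}
Fix $X_1,\dots,X_k$ and $\varepsilon>0$. There is $\delta>0$ such
that the following holds for all large $n$. Given unit vectors
$\xi_i\in(\C^{X_i})^{\otimes n}$, $1\leq i\leq k$, there is a set
$J\subset\{1,\dots,n\}$, with $\delta n\leq|J|\leq n/2$, such that
each $\xi_i$, regarded as a matrix $F_i$ with rows indexed by
$X_i^J$, can be written as
\begin{eqnarray}
F_i & = & \sum_zc_z\,\Omega_{i,z}^{1/2}C_{i,z}+E_i. \label{dec}
\end{eqnarray}
Here the sum is finite, each $\Omega_{i,z}$ is a tensor product of
$|J|$ states on $\C^{X_i}$, each $C_{i,z}$ is a contraction, and
\[
c_z\geq0,\qquad\sum_zc_z\leq e^{\varepsilon|J|},\qquad
\|E_i\|_2\leq\frac1{3k}.
\]
\end{lemma}

We begin with an entropic version. Conditioning on a few random
coordinates in order to remove correlations is a known device; see
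\cite{rt,aus} for probability measures and \cite{bh} for quantum
states tested by local measurements. Here we need a bound on the
relative entropy of the unmeasured state of linearly many sites. We
get it by showing that the outcomes from a large set of sites predict
a new site almost as well as the full quantum state of a smaller set.

\begin{lemma}\label{pinning}
Fix $\kappa\geq2$ and $\eta>0$. There is $\delta>0$ such that the
following holds for all large $n$. Every state $\rho$ on
$(\C^\kappa)^{\otimes n}$ has a marginal $\rho_J$, with
$\delta n\leq|J|\leq n/2$, which is a mixture
$\rho_J=\sum_zp_z\rho^z$ of at most $e^{\eta|J|}$ states such that
\begin{eqnarray}
\sum_zp_z\,D\Big(\rho^z\,\Big\|\,\bigotimes_{a\in J}\rho^z_a\Big)
& \leq & 3\eta|J|. \label{pin}
\end{eqnarray}
Here $\rho^z_a$ denotes the marginal of $\rho^z$ at the site $a$.
\end{lemma}

\begin{proof}
Let $L$ be the number of outcomes of our measurement on $\C^\kappa$,
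and let $K=K(\kappa,\eta)$ be given by Lemma \ref{measure}. Choose
integers $R\geq2$ and $N\geq1$ such that
\begin{eqnarray}
\frac{K\log\kappa+\log L}{R}\leq\eta,\qquad
\frac{2\log\kappa}{N}\leq\eta, \label{RN}
\end{eqnarray}
and let $\delta=1/(4R^{2N})$. We assume that $n\geq2R^{2N}$.

List the sites in a uniformly random order $A_1,\dots,A_n$. Let $Z_a$
be the outcome of measuring $A_a$. All entropies are computed for a
fixed order, and ${\mathbb E}$ denotes the average over the orders.
Averaged entropies are unchanged when the indices are permuted.
Define
\begin{eqnarray*}
s(l) & := & {\mathbb E}\,H(A_{l+1}|A_1\cdots A_l),\qquad0\leq l<n.
\end{eqnarray*}
By Theorem \ref{facts}(b), $s$ is non--increasing and
$|s|\leq\log\kappa$. Let $m_0=\lfloor n/(2R^{2N})\rfloor$ and
$m_t=R^{2t}m_0$, so that $\delta n\leq m_0$ and $m_N\leq n/2$. The
$N$ differences $s(m_t)-s(m_{t+1})$, $0\leq t<N$, add up to at most
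$2\log\kappa$. Hence there is an integer $m$ such that $j:=R^2m$
satisfies
\begin{eqnarray}
\delta n\leq j\leq n/2,\qquad s(m)-s(j)\leq\eta. \label{plateau}
\end{eqnarray}

Let $B$ consist of the last $m$ sites. By the chain rule and Theorem
\ref{facts}(c),
\begin{eqnarray*}
\sum_{l=0}^{Rm-1}{\mathbb E}\,I(Z_{l+1}:B|Z_1\cdots Z_l) & = &
{\mathbb E}\,I(Z_1\cdots Z_{Rm}:B)\ \leq\ m\log\kappa.
\end{eqnarray*}
Thus for some $l<Rm$, the variable $Z:=(Z_1,\dots,Z_l)$ satisfies
${\mathbb E}\,I(Z_{l+1}:B|Z)\leq(\log\kappa)/R$. We apply (\ref{ic})
for each order and each value of $Z$, and then average. Using also
Theorem \ref{facts}(b), we get
\begin{eqnarray}
{\mathbb E}\,H(A_{l+1}|Z) & = &
{\mathbb E}\,H(A_{l+1}|BZ)+{\mathbb E}\,I(A_{l+1}:B|Z)\nonumber\\
& \leq & s(m)+\eta+\frac{K\log\kappa}{R}. \label{onesite}
\end{eqnarray}

Let $J$ consist of the sites $A_{l+1},\dots,A_{l+j}$. By symmetry,
(\ref{onesite}) holds for each of them. The variable $Z$ takes at
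most $L^{Rm}=L^{j/R}$ values. By Theorem \ref{facts}(c), the chain
rule, and the monotonicity of $s$,
\begin{eqnarray}
{\mathbb E}\,H(J|Z) & \geq & {\mathbb E}\,H(J)-\frac{j\log L}{R}
\ \geq\ j\,s(j)-\frac{j\log L}{R}. \label{allsites}
\end{eqnarray}
From (\ref{RN})--(\ref{allsites}) we conclude that
\begin{eqnarray*}
{\mathbb E}\Big[\sum_{a\in J}H(a|Z)-H(J|Z)\Big] & \leq & 3\eta j.
\end{eqnarray*}
Fix an order for which the bracket is at most $3\eta j$. Let $p_z$ be
the law of $Z$, and $\rho^z$ the state of $J$ given $Z=z$. The sites
of $J$ have not been measured, so $\rho_J=\sum_zp_z\rho^z$. The
bracket is equal to the left--hand side of (\ref{pin}). Finally,
$L^{j/R}\leq e^{\eta j}$ by (\ref{RN}).
\end{proof}

We can now prove Lemma \ref{decomposition}.

\begin{proof}
Regard $\xi_1\otimes\cdots\otimes\xi_k$ as a state of $n$ sites, each
of dimension $\kappa=|X_1|\cdots|X_k|$. We may assume that
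$\kappa\geq2$. Apply Lemma \ref{pinning} with
$\eta=\varepsilon/(27k^2+1)$, and put $j=|J|$.

Let $\rho_i^z$ be the marginal of $\rho^z$ on
$(\C^{X_i})^{\otimes J}$, and let $\Omega_{i,z}$ be the product of
the one--site marginals of $\rho_i^z$. Taking partial traces and
using Theorem \ref{facts}(a), we have
\[
F_iF_i^*=\sum_zp_z\rho_i^z,\qquad
\sum_zp_zD(\rho_i^z\|\Omega_{i,z})\leq3\eta j.
\]
Define $\lambda$ by $\log\lambda=9k^2(3\eta j+1)$. Applying Lemma
\ref{substate}(a) for each $z$ and averaging, we find
$\Delta_i\geq0$ with
\[
F_iF_i^*\leq\sum_z\lambda p_z\Omega_{i,z}+\Delta_i,\qquad
\tr\Delta_i\leq\frac1{9k^2}.
\]
Lemma \ref{substate}(b) gives (\ref{dec}) with
$c_z=(\lambda p_z)^{1/2}$ and $E_i=\Delta_i^{1/2}C_i$, for some
contraction $C_i$. Thus $\|E_i\|_2\leq1/(3k)$. By the Schwarz
inequality,
\begin{eqnarray*}
\sum_zc_z & \leq & \left(\lambda e^{\eta j}\right)^{1/2}\ =\
e^{(\varepsilon j+9k^2)/2}.
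\end{eqnarray*}
This is at most $e^{\varepsilon j}$ as soon as
$\delta n\geq9k^2/\varepsilon$.
\end{proof}

\section{Main results}

\begin{theorem}\label{main}
{\bf (Tensorization theorem for multilinear forms.)} \ For every
$k$--linear form $T$ on finite dimensional complex Hilbert spaces,
and every $n\geq1$,
\begin{eqnarray}
\|(T\otimes\overline T)^{\otimes n}\| & = &
\|T\otimes\overline T\|^n. \label{power}
\end{eqnarray}
The quantity ${\mathcal N}(T):=\|T\otimes\overline T\|^{1/2}$
satisfies, for all $k$--linear forms $T$ and $S$,
\begin{eqnarray}
\|T\|\leq{\mathcal N}(T),\qquad
{\mathcal N}(T\otimes S)={\mathcal N}(T)\,{\mathcal N}(S).
\label{mult}
\end{eqnarray}
In particular, (\ref{main2}) holds. If $T$ is real, then
$\lim_{n\to\infty}\|T^{\otimes n}\|^{1/n}=\|T\otimes T\|^{1/2}$.
\end{theorem}

\begin{proof}
We may assume that $T\neq0$. Let $Q=T\otimes\overline T$ and
$\ell_n=\log\|Q^{\otimes n}\|$. By (\ref{super}), the sequence
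$\ell_n$ is superadditive. It is $O(n)$, because the norm of a form
is at most the Euclidean norm of its kernel. Therefore
\begin{eqnarray}
\phi & := & \lim_{n\to\infty}\frac{\ell_n}{n}\ =\
\sup_{n\geq1}\frac{\ell_n}{n}\ <\ \infty. \label{fekete}
\end{eqnarray}
To prove (\ref{power}), it is enough to show that
$\phi\leq\log\|Q\|$.

Fix $\varepsilon>0$ and take $n$ large. The form $W=Q^{\otimes n}$ is
a product of $2n$ factors $T_a$, each equal to $T$ or $\overline T$.
Choose unit vectors $\xi_1,\dots,\xi_k$ at which $\|W\|$ is attained,
and apply Lemma \ref{decomposition} to them, with $2n$ sites. We
obtain a set $J$ of $j\geq2\delta n$ sites, where $\delta$ does not
depend on $n$, and the decompositions (\ref{dec}).

The errors $E_i$ can be dropped because the $\xi_i$ are maximizers.
Indeed, by multilinearity,
\begin{eqnarray}
|W(F_1-E_1,\dots,F_k-E_k)| & \geq &
\|W\|-\left[\left(1+\frac1{3k}\right)^k-1\right]\|W\|\nonumber\\
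& \geq & \frac12\|W\|. \label{lower}
\end{eqnarray}

Write $W=T_J\otimes S$, where $T_J$ is the product of the factors in
$J$ and $S$ is the product of the others. Up to the order of its
factors, $S\otimes\overline S$ is $Q^{\otimes(2n-j)}$. By
(\ref{fekete}),
\begin{eqnarray}
\|S\otimes\overline S\| & \leq & e^{(2n-j)\phi}. \label{big}
\end{eqnarray}
If $\Omega_i=\bigotimes_{a\in J}\omega_{i,a}$ are product states,
then
\begin{eqnarray}
(T_J\otimes\overline{T_J})(\Omega_1^{1/2},\dots,\Omega_k^{1/2}) & = &
\prod_{a\in J}(T_a\otimes\overline{T_a})
(\omega_{1,a}^{1/2},\dots,\omega_{k,a}^{1/2})\nonumber\\
& \leq & \|Q\|^j, \label{small}
\end{eqnarray}
since $\|\omega_{i,a}^{1/2}\|_2=1$ and
$\|T_a\otimes\overline{T_a}\|=\|Q\|$.

We now expand the left--hand side of (\ref{lower}) by means of
(\ref{dec}), and apply Lemma \ref{reflection} to every term. By
(\ref{big}) and (\ref{small}),
\begin{eqnarray*}
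\frac12e^{\ell_n} & \leq &
\sum_{z_1,\dots,z_k}c_{z_1}\cdots c_{z_k}\,
\|Q\|^{j/2}e^{(2n-j)\phi/2}\\
& \leq & e^{k\varepsilon j}\,\|Q\|^{j/2}e^{(2n-j)\phi/2}.
\end{eqnarray*}
Taking logarithms and dividing by $j/2$, we obtain
\begin{eqnarray*}
\phi & \leq & \log\|Q\|+2k\varepsilon+
\frac{2(n\phi-\ell_n)+2\log2}{j}.
\end{eqnarray*}
Since $n\phi-\ell_n=o(n)$ and $j\geq2\delta n$, the last term tends
to $0$ as $n\to\infty$. Letting then $\varepsilon\to0$, we get
(\ref{power}).

The inequalities $\|T\|\leq{\mathcal N}(T)$ and
${\mathcal N}(T\otimes S)\geq{\mathcal N}(T){\mathcal N}(S)$ follow
from (\ref{super}). For the converse of the second one, apply
(\ref{rp2}) to the forms $T\otimes\overline T$ and
$S\otimes\overline S$, and then use (\ref{power}):
\begin{eqnarray*}
{\mathcal N}(T\otimes S)^4 & \leq &
\|(T\otimes\overline T)^{\otimes2}\|\cdot
\|(S\otimes\overline S)^{\otimes2}\|\ =\
{\mathcal N}(T)^4{\mathcal N}(S)^4.
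\end{eqnarray*}
This proves (\ref{mult}), and hence (\ref{main2}). For real $T$, the
limit exists by (\ref{super}), and (\ref{power}) computes it along
the even integers.
\end{proof}

No better bound of this type is possible. If ${\mathcal N}'$
dominates the norm, is submultiplicative, and is invariant under
conjugation, then
${\mathcal N}'(T)^2\geq{\mathcal N}'(T\otimes\overline T)\geq
{\mathcal N}(T)^2$.

\par We turn next to $L^r$ norms. Let $B$ be a $k$--linear map from
finite dimensional Hilbert spaces either into $L^r$ of a probability
space, or into matrices with the norm $\|\cdot\|_r$. Let $\|B\|$ be
its norm. For $\xi=(\xi_1,\dots,\xi_k)$, put
$\overline B(\xi)=\overline{B(\overline\xi)}$. The tensor product of
two maps of the same kind is determined by
\[
(B\otimes B')(\xi_1\otimes\xi_1',\dots,\xi_k\otimes\xi_k')
=B(\xi)\otimes B'(\xi').
\]

\begin{theorem}\label{even}
{\bf (Tensorization theorem for $L^r$ norms.)} \ Let $r$ be an even
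positive integer. For maps $B,B_1,\dots,B_n$ as above, all of the
same kind,
\[
\|(B\otimes\overline B)^{\otimes n}\|=\|B\otimes\overline B\|^n,\qquad
\|B_1\otimes\cdots\otimes B_n\|\leq
\prod_{j=1}^n\|B_j\otimes\overline{B_j}\|^{1/2}.
\]
\end{theorem}

\begin{proof}
Let $\tau$ be the integral or the trace. The map
$B^\sharp(\xi):=B(\overline\xi)^*$ is $k$--linear and has the same
norm as $B$. Define the $kr$--linear form
\begin{eqnarray*}
T_B(\xi^1,\dots,\xi^r) & := &
\tau\left[B(\xi^1)B^\sharp(\xi^2)\cdots
B(\xi^{r-1})B^\sharp(\xi^r)\right].
\end{eqnarray*}
H\"older's inequality gives $\|T_B\|\leq\|B\|^r$. Evaluation at
$(\xi,\overline\xi,\dots,\xi,\overline\xi)$ gives $\|B(\xi)\|_r^r$.
Hence $\|T_B\|=\|B\|^r$. Comparing kernels, we see that
$T_{B\otimes B'}=T_B\otimes T_{B'}$ and
$T_{\overline B}=\overline{T_B}$. Theorem \ref{main} now applies.
\end{proof}

The case $k=1$ is already of interest. Let $\Phi$ be a linear map
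between matrix algebras. Then all the tensor powers of
$\Phi\otimes\overline\Phi$ are hypercontractive from $L^2$ to $L^r$
as soon as $\Phi\otimes\overline\Phi$ is. The case $k=2$ answers the
question about Wick products.

\begin{theorem}\label{wicktheorem}
{\bf (Dimension two decides the inequality for Wick products.)} \ Let
$\mu$ be any probability measure on $\R$ with finite moments of every
order. Let $a$ and $b$ be real numbers, and $r$ an even positive
integer. Let $C_d\in[1,\infty]$ be the best constant in
\begin{eqnarray}
\|\Gamma(a)\varphi\diamond\Gamma(b)\psi\|_r & \leq &
C_d\,\|\varphi\|_2\cdot\|\psi\|_2, \label{Cd}
\end{eqnarray}
for complex polynomials on $(\R^d,\mu^{\otimes d})$. Then
$C_{2d}=C_2^{\,d}$ and $C_d\leq C_2^{\,d/2}$ for all $d$. Moreover,
the following statements are equivalent:
\begin{itemize}
\item[(i)] $C_2=1$.
\item[(ii)] $\sup_dC_d<\infty$.
\item[(iii)] Let ${\mathcal H}$ be the closure of the polynomials in
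$L^2(\R^{\mathbb N},\mu^{\otimes{\mathbb N}})$. The map
$(\varphi,\psi)\mapsto\Gamma(a)\varphi\diamond\Gamma(b)\psi$ extends
to a bilinear map of norm $1$ from ${\mathcal H}\times{\mathcal H}$
into $L^r(\R^{\mathbb N},\mu^{\otimes{\mathbb N}})$.
\end{itemize}
\end{theorem}

\begin{proof}
Let ${\mathcal P}_m\subset L^2(\mu)$ be the span of
$P_0,\dots,P_m$, and use the normalized non--zero $P_n$ as a basis.
Define $B_m:{\mathcal P}_m\times{\mathcal P}_m\to L^r(\mu)$ by
$B_m(\varphi,\psi)=\Gamma(a)\varphi\diamond\Gamma(b)\psi$. Since $a$,
$b$ and the $P_n$ are real, $\overline{B_m}=B_m$. By (\ref{defwick}),
$B_m^{\otimes d}$ is the map in (\ref{Cd}), restricted to polynomials
of degree at most $m$ in each variable. Thus $\|B_m^{\otimes d}\|$
increases to $C_d$ as $m\to\infty$. The first assertion follows from
Theorem \ref{even}.

If (i) holds, then $C_d=1$ for all $d$. Every polynomial depends on
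finitely many variables, so (iii) follows by density. Clearly (iii)
implies (ii). Finally, (ii) implies (i), because $C_{2d}=C_2^{\,d}$.
\end{proof}

The same proof covers any number of factors, and any real diagonal
operators on the span of the $P_n$, tensorized, in place of
$\Gamma(a)$ and $\Gamma(b)$. For $r=2$ one variable is already
enough, since the kernel in the orthonormal polynomials can be made
non--negative. For $r\geq4$, the form $T_B$ involves integrals of
products of the $P_n$, which in general take both signs.

\par We now consider quantum channels. A {\em channel} is a trace
preserving map $\Phi(X)=\sum_uK_uXK_u^*$ between matrix algebras. Its
conjugate $\overline\Phi$ is obtained by replacing each $K_u$ with
$\overline{K_u}$, and $\Phi$ is {\em real} if $\overline\Phi=\Phi$.
Recall that $\nu_p(\Phi)=\max_\rho\|\Phi(\rho)\|_p$. By convexity,
the maximum is attained at a pure state.

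\begin{theorem}\label{channels}
{\bf (Two--copy formula and weak multiplicativity.)} \ Let
$p\in\{2,3,\dots\}\cup\{\infty\}$. For all channels
$\Phi,\Phi_1,\dots,\Phi_n$,
\begin{eqnarray}
\nu_p\left((\Phi\otimes\overline\Phi)^{\otimes n}\right) & = &
\nu_p(\Phi\otimes\overline\Phi)^n, \label{ch1}\\
\nu_p(\Phi_1\otimes\cdots\otimes\Phi_n) & \leq &
\prod_{j=1}^n\nu_p(\Phi_j\otimes\overline{\Phi_j})^{1/2}\ \leq\
\prod_{j=1}^n\nu_p(\Phi_j)^{1/2}. \label{ch2}
\end{eqnarray}
For every real $p>1$, inequality (\ref{weak}) holds with
$\alpha=m'/(2p')$, where $m=\lceil p\rceil$ and primes denote
conjugate exponents.
\end{theorem}

\begin{proof}
Let $p\geq2$ be an integer, and define the $2p$--linear form
\begin{eqnarray*}
T_\Phi(\xi_1,\zeta_1,\dots,\xi_p,\zeta_p) & := &
\tr\left[\Phi(\xi_1\zeta_1^t)\cdots\Phi(\xi_p\zeta_p^t)\right].
\end{eqnarray*}
Let $V_\xi$ be the matrix with columns $K_u\xi$. Then
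$\Phi(\xi\zeta^t)=V_\xi V_{\overline\zeta}^*$. For unit vectors,
H\"older's inequality gives
\[
\|\Phi(\xi\zeta^t)\|_p\leq\|V_\xi\|_{2p}\|V_{\overline\zeta}\|_{2p}
\leq\nu_p(\Phi).
\]
Hence $\|T_\Phi\|\leq\nu_p(\Phi)^p$. Taking all $\xi_l=\xi$ and all
$\zeta_l=\overline\xi$ shows that equality holds. Comparing kernels,
we have $T_{\Phi\otimes\Psi}=T_\Phi\otimes T_\Psi$ and
$T_{\overline\Phi}=\overline{T_\Phi}$. Theorem \ref{main} gives
(\ref{ch1}) and the first inequality in (\ref{ch2}).

For the second inequality, observe that every output of
$\Phi\otimes\overline\Phi$ is an output of $\Phi\otimes{\rm id}$. It
remains to recall the known bound
$\nu_p(\Phi\otimes{\rm id})\leq\nu_p(\Phi)$ of \cite{ahw}. To check
it, let $\Phi^c(X)=(\tr K_uXK_v^*)_{u,v}$. On a pure state, $\Phi$
and $\Phi^c$ have outputs with the same non--zero eigenvalues, so
$\nu_p(\Phi^c)=\nu_p(\Phi)$. Likewise, if $F$ is a unit vector of the
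bipartite input space, the corresponding output of
$\Phi\otimes{\rm id}$ has the same non--zero eigenvalues as
$\Phi^c(FF^*)$. The bound follows. The case $p=\infty$ is obtained by
letting $p\to\infty$.

Finally, let $p>1$ be real and $m=\lceil p\rceil$. Every state
$\sigma$ satisfies $\|\sigma\|_m\leq\|\sigma\|_p$. It also satisfies
$\|\sigma\|_p^{p'}\leq\|\sigma\|_m^{m'}$, because R\'enyi entropies
decrease with their order. Therefore
\[
\nu_p(\Phi^{\otimes n})\leq\nu_m(\Phi^{\otimes n})^{m'/p'}
\leq\nu_m(\Phi)^{\alpha n}\leq\nu_p(\Phi)^{\alpha n}.
\]
\end{proof}

The exponent $1/2$ in the last term of (\ref{ch2}) is optimal.
Indeed, Hayden and Winter \cite{hw} constructed, for each $p>1$,
channels with $\nu_p(\Phi)\to0$ and
$\nu_p(\Phi\otimes\overline\Phi)\geq c_p\,\nu_p(\Phi)$, where
$c_p>0$. The case $p=\infty$ is covered by (\ref{anti}) below.

\par Our last application concerns product vectors. For a matrix
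$0\leq M\leq I$ on $\C^{X_1}\otimes\cdots\otimes\C^{X_k}$, let $h(M)$
be the maximum of $\langle\xi,M\xi\rangle$ over the unit vectors
$\xi=\xi_1\otimes\cdots\otimes\xi_k$. In $h(M^{\otimes n})$, each of
the $k$ parties holds its $n$ copies jointly. Thus $h(M^{\otimes n})$
is the largest probability with which $k$ unentangled provers can
pass $n$ parallel repetitions of the test $M$; see \cite{hm}.

Let $\Pi$ be the projection on the antisymmetric subspace of
$\C^N\otimes\C^N$, $N\geq2$, and let $\sigma_N=\Pi/\tr\Pi$ be the
antisymmetric state. The relative entropy of entanglement $E_R(\rho)$
is the minimum of $D(\rho\|\sigma)$ over separable states $\sigma$.
For $\sigma_N$, the two--copy value was found in \cite{vw}, and the
regularized value was bounded below by $\frac12\log(4/3)$ in
\cite{csw}.

\begin{corollary}
For every $M$ as above and every $n\geq1$,
\begin{eqnarray}
h(M^{\otimes n})\leq h(M\otimes\overline M)^{n/2}\leq h(M)^{n/2}.
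\label{rep}
\end{eqnarray}
The first inequality is an equality when $M$ is real and $n$ is even.
Moreover,
\begin{eqnarray}
\lim_{n\to\infty}\frac1nE_R(\sigma_N^{\otimes n}) & = &
\frac12\log\frac{2N}{N-1}. \label{ER}
\end{eqnarray}
\end{corollary}

\begin{proof}
The $(k+1)$--linear form
$T_M(\xi_1,\dots,\xi_k,\zeta)=
\zeta^tM^{1/2}(\xi_1\otimes\cdots\otimes\xi_k)$
satisfies $\|T_M\|^2=h(M)$, $T_{M\otimes M'}=T_M\otimes T_{M'}$, and
$T_{\overline M}=\overline{T_M}$. Theorem \ref{main} gives the first
inequality in (\ref{rep}) and the case of equality. For the second
inequality we use $M\otimes\overline M\leq M\otimes I$. The marginal
of a product vector on the first copy is a mixture of product
vectors, so $h(M\otimes I)=h(M)$.

We next repeat the known two--copy computation \cite{vw,ghp}. We have
$\Pi=(I-{\mathcal F})/2$, where ${\mathcal F}$ is the flip, and so
$h(\Pi)=1/2$. Regard the unit vectors of the two parties, on two
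copies, as $N\times N$ matrices $X$ and $Y$. The expectation of
$\Pi\otimes\Pi$ is then
\[
\frac14\left(1-\|X^*Y\|_2^2-\|YX^*\|_2^2+|\tr X^*Y|^2\right).
\]
Each of the two squared norms is at least $|\tr X^*Y|^2/N$, and
$|\tr X^*Y|\leq1$. Equality holds throughout for $X=Y=I/\sqrt N$.
Since $\Pi$ is real, we conclude that
\begin{eqnarray}
h(\Pi^{\otimes2n}) & = & h(\Pi\otimes\Pi)^n\ =\
\left(\frac{N-1}{2N}\right)^n. \label{anti}
\end{eqnarray}

Finally, $E_R(\sigma_N^{\otimes n})=-\log h(\Pi^{\otimes n})$.
Measuring $\Pi^{\otimes n}$ gives the lower bound. For the upper
bound, average an optimal product vector over the conjugations by
$U\otimes U$, with $U$ unitary, independently on each copy. The
result is a separable state that commutes with $\Pi^{\otimes n}$ and
equals $h(\Pi^{\otimes n})\,\sigma_N^{\otimes n}$ on its range. The
limit in (\ref{ER}) exists by subadditivity, and (\ref{anti}) gives
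its value.
\end{proof}

\end{document}
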